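\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[textwidth=16.1cm,centering]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sd}{sd}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\UU}{\mathscr{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mres}{\,\llcorner\,}
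\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}

\title{Convergence of minimisers of Ginzburg-Landau type functionals\\
in arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Ginzburg-Landau type functionals with $k$-growth whose potential vanishes on a closed, $(k-2)$-connected manifold~$\NN$, in any dimension $n+k$. Although their energy diverges, minimisers with conical Dirichlet data are shown to be uniformly bounded in $W^{1,q}$ for every $q<k$. They subconverge to a map which is $k$-harmonic and locally minimising away from a solution of the Plateau problem in codimension~$k$, and whose topological singular set is that solution. For $k=2$ the bounds and the convergence extend to a class of non-Abelian targets that contains all compact homogeneous spaces. The proof uses neither the Euler-Lagrange equation nor any symmetry of~$\NN$.
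\end{abstract}

\section{Introduction}

Fix integers $n\geq0$, $k\geq2$, $m\geq 2$ and a smooth bounded domain $\Omega\subseteq\R^{n+k}$. This paper is about the minimisers $u_\eps\colon\Omega\to\R^m$ of
\begin{equation}\label{energy}
 E_\eps(u):=\int_\Omega e_\eps(u),\qquad e_\eps(u):=\frac1k|\nabla u|^k+\frac1{\eps^k}f(u),
\end{equation}
under the condition $u=v$ on $\partial\Omega$. The potential $f\geq0$ vanishes on a closed manifold $\NN$, and $v$ takes values in $\NN$. The topology of $v$ may force the minimal energy to be of order $|\log\eps|$.

Canevari and Orlandi~\cite{CO2} identified the $\Gamma$-limit of $|\log\eps|^{-1}E_\eps$ for $(k-2)$-connected $\NN$, after the work of Alberti, Baldo and Orlandi~\cite{ABO} on spheres. They deduced that the energy of minimisers concentrates on a mass-minimising $n$-chain with coefficients in $\pi_{k-1}(\NN)$. This describes the defects, but it says nothing about the maps $u_\eps$ themselves. An error of size $o(|\log\eps|)$ leaves room for unbounded oscillations throughout $\Omega$. The question, which goes back to Bethuel, Brezis and H\'elein~\cite{BBH}, is whether $u_\eps$ converges to a harmonic map with the predicted singularities.

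The known answers concern either point defects or codimension two. For $n=0$ we refer to~\cite{BBH} for the circle, to Hong~\cite{Hong} and Han and Li~\cite{HanLi} for $\Sp^{k-1}$, and to Monteil, Rodiac and Van Schaftingen~\cite{MRVS} for $k=2$ and general $\NN$. For $n\geq1$, $k=2$ and $\NN=\Sp^1$, convergence was proved by Rivi\`ere~\cite{Riviere} and Lin and Rivi\`ere~\cite{LR}, and for critical points by Bethuel, Brezis and Orlandi~\cite{BBO}. These proofs exploit the linear equations satisfied by $u\times\mathrm du$. Canevari~\cite{Can} treated the Landau-de Gennes model in dimension three. The closest results to ours are two recent papers by Canevari, Fu and Wang, both for $k=2$. The first~\cite{CFW1} deals with local minimisers in any dimension when $\pi_1(\NN)$ is finite. The second~\cite{CFW2} proves $W^{1,q}$-bounds and convergence of global minimisers for general $\NN$ in dimension three. When $k\geq3$ and $n\geq1$ we know of no compactness theorem for minimisers, even for $\NN=\Sp^{k-1}$.

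Here we prove such a theorem for all $n$, all $k$ and all the manifolds considered in~\cite{CO2}. Our hypotheses are the following.
\begin{enumerate}[label=(H\textsubscript{\arabic*})]
\item $f\in C^2(\R^m)$ is non-negative.
\item $\NN:=f^{-1}(0)$ is a smooth, closed, $(k-2)$-connected manifold, and $G:=\pi_{k-1}(\NN)$ is non-trivial and Abelian.
\item $f\geq c_0\dist^2(\cdot,\NN)$ for some $c_0>0$.
\item There is a smooth closed $(n-1)$-submanifold $\Sigma\subseteq\partial\Omega$, possibly empty, such that $v\colon\partial\Omega\setminus\Sigma\to\NN$ is locally Lipschitz. Near each point of $\Sigma$ there are smooth coordinates $(a,y)\in\R^{n-1}\times\R^k$ on $\partial\Omega$ in which $\Sigma=\{y=0\}$ and $v=\hat v(a,|y|,y/|y|)$, with $\hat v$ Lipschitz.
\end{enumerate}
Let $\mu_\eps:=|\log\eps|^{-1}e_\eps(u_\eps)\,\mathrm dx\mres\Omega$, and let $\mathbf S$ be the topological singular set of~\cite{CO1}. By~\cite{CO2}, along a subsequence $\mathbf S(u_\eps)$ converges to a chain $S_{\min}$ that minimises mass in its homology class, and $\mu_\eps$ converges weakly$^*$ to the mass measure $\mu$ of $S_{\min}$.

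\begin{mainthm}\label{th:main}
Assume {\rm(H\textsubscript1)--(H\textsubscript4)}, and let $u_\eps$ minimise~\eqref{energy} with boundary datum $v$. There is a constant $C$ such that, for all small $\eps$,
\begin{equation}\label{W1q}
 \int_\Omega|\nabla u_\eps|^q\leq\frac{C}{k-q}\qquad\text{for every } 1\leq q<k.
\end{equation}
Along a subsequence on which $\mu_\eps\rightharpoonup\mu$, there is a map $u_0\colon\Omega\to\NN$ with trace $v$ such that:
\begin{enumerate}[label=(\roman*)]
\item $E_\eps(u_\eps)$ stays bounded on each compact subset of $\overline\Omega\setminus(\Sigma\cup\spt\mu)$;
\item $u_\eps\to u_0$ strongly in $W^{1,q}(\Omega)$ for all $q<k$ and in $W^{1,k}_{\rm loc}(\Omega\setminus\spt\mu)$, and $\eps^{-k}f(u_\eps)\to0$ in $L^1_{\rm loc}(\Omega\setminus\spt\mu)$;
\item in each ball compactly contained in $\Omega\setminus\spt\mu$, the map $u_0$ minimises $\int|\nabla\cdot|^k$ among $\NN$-valued maps with the same trace;
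\item $\mathbf S(u_0)=S_{\min}$ in $\Omega$.
\end{enumerate}
\end{mainthm}

By~\cite{HL,Luckhaus}, $u_0$ is then of class $C^{1}$ in $\Omega\setminus\spt\mu$, except on a relatively closed set of dimension at most $n-1$. The method also applies to many non-Abelian targets.

\begin{mainthm}\label{th:nonab}
Let $k=2$. Replace {\rm(H\textsubscript2)} with the assumption that $\NN$ is a smooth, closed, connected manifold and that the centre of $\pi_1(\NN)$ has finite index. Then~\eqref{W1q} and {\rm(i)--(iii)} hold, with $\mu$ a weak$^*$ limit of $\mu_\eps$.
\end{mainthm}

The difficulty is that, for infinite $G$, a map without defects can still carry a large topological flux; for $\NN=\Sp^1$ this is the gradient of the phase. No local argument bounds the flux. Nor can it be cut off near the defects, because a competitor must not waste any fixed fraction of the energy stored there. We remove it by letting it cross the defect region through thin, randomly placed walls. The resulting inequality is integrated against a small power of the distance from the defects, an idea we take from the theory of very weak solutions of Iwaniec and Sbordone~\cite{IS} and Lewis~\cite{Lewis}. The construction needs the following linear extension estimate.

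\begin{mainprop}\label{prop:fill}
Assume {\rm(H\textsubscript2)}, fix $z_0\in\NN$, and let $1\leq j\leq k$ and $\gamma\in W^{1,k}(\partial B^j,\NN)$. If $j=k$, suppose that $\gamma$ is null-homotopic. Then $\gamma$ has an extension $w\in W^{1,k}(B^j,\NN)$ with
\[
 \int_{B^j}|\nabla w|^k\leq C\Big(1+\int_{\partial B^j}|\nabla\gamma|^k\Big).
\]
If $j<k$, one can take $w=z_0$ on a ball of fixed radius.
\end{mainprop}

\begin{remark}
The statement in~\cite{CO2} allows $f\in C^1$ and any $v\in W^{1-1/k,k}$. We do not reach that generality. The conical structure in (H\textsubscript4) is used for the monotonicity formula at the boundary. We also leave open whether $\nabla u_\eps$ is bounded in $L^{k,\infty}$.
\end{remark}

Section~\ref{sect:setting} collects the results we quote and states the main estimate, Theorem~\ref{th:weighted}. Section~\ref{sect:scale} introduces the distance from the defects. The competitor is built in Section~\ref{sect:upper}, where Theorem~\ref{th:weighted} is proved. Theorems~\ref{th:main} and~\ref{th:nonab} follow in Sections~\ref{sect:proofA} and~\ref{sect:proofB}. The proof of Proposition~\ref{prop:fill} is in the appendix.

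\section{Setting of the problem and statement of the main estimate}\label{sect:setting}

We put $d:=n+k$, $k':=k/(k-1)$ and $\lambda:=|\log\eps|$, and we always take $\eps$ small. The constants in $\lesssim$, $\simeq$, $c$, $C$ are independent of $\eps$. If $F$ is a $j$-dimensional set, $E_\eps(w,F)$ is the integral over $F$, with respect to $\mathscr H^j$, of the energy density computed with the tangential gradient.

Let $\UU$ be a thin closed tubular neighbourhood of $\NN$ and $\Pi\colon\UU\to\NN$ the nearest-point projection. On $\UU$ we have $f\simeq\dist^2(\cdot,\NN)$. The homotopy class $[\gamma]$ of a $\UU$-valued map means that of $\Pi\circ\gamma$. By (H\textsubscript2), free and based classes of maps $\Sp^{k-1}\to\NN$ agree.

\subsection{Known results}

Let $|\cdot|$ be the norm on $G$ defined in~\cite[Section~2.1]{CO2}.
\begin{enumerate}[label=(K\textsubscript{\arabic*})]
\item \cite[Appendix~A]{CO2}. The group $G$ is finitely generated, $|\cdot|$ is comparable to the word length, and $|[\gamma]|^{k'}\lesssim1+\int|\nabla\gamma|^k$ for $\gamma\in W^{1,k}(\Sp^{k-1},\NN)$.
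\item \cite[Proposition~C.1]{CO2}. Let $w\in W^{1,k}(B^k_2,\R^m)$ be $\UU$-valued outside $B^k_1$, with class $g\neq0$ on the boundary. If $\eps|\log\eps||g|$ is small enough, then $E_\eps(w)\geq|g||\log\eps|-C|g|(1+|\log|g||)$.
\item \cite[Theorem~3.1]{CO1}. The operator $\mathbf S$ is continuous along sequences that are bounded in $L^\infty$ and converge strongly in $W^{1,k-1}(\Omega)$.
\end{enumerate}
Place one generator in each cell of a regular grid. By (K\textsubscript1), this represents any $g\in G$ by a map $B^{k-1}\to\NN$ which equals $z_0$ on the boundary and has Lipschitz constant $\lesssim(1+|g|)^{1/(k-1)}$. To \emph{insert} $g$ in a map is to put a scaled copy of this representative in a $(k-1)$-ball where the map equals $z_0$.

We also use the Lov\'asz local lemma~\cite[Chapter~5]{AS}. Consider finitely many events, each determined by some members of a family of independent random variables. If each event shares variables with at most $\Delta\geq 1$ others and has probability at most $1/(4\Delta)$, then with positive probability none of them occurs.

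\subsection{The main estimate}

\begin{mainthm}\label{th:weighted}
Assume {\rm(H\textsubscript1)--(H\textsubscript4)}. There are a closed set $Z$, with $Z\cap\partial\Omega=\Sigma$, and $1$-Lipschitz functions $\rho_\eps\colon\R^d\to(0,1]$ such that
\begin{gather}
 |\{\rho_\eps<s\}\cap B_r(x)|\leq Cs^kr^n\qquad\text{for } x\in\R^d,\ 0<s\leq r\leq 1,\label{porous}\\
 \int_\Omega\rho_\eps^{\alpha}\,e_\eps(u_\eps)\leq\frac C\alpha\qquad\text{for }0<\alpha\leq k.\label{weighted}
\end{gather}
If $\mu_\eps\rightharpoonup\mu$, then $\liminf_{\eps\to 0}\rho_\eps(x)>0$ for all $x\notin Z\cup\spt\mu$. The set $Z$ does not depend on $\eps$ and can be chosen to miss any given point of $\Omega$.
\end{mainthm}

Taking $\alpha=1/\log(2/r)$ gives $E_\eps(u_\eps,\Omega\cap\{\rho_\eps>r\})\lesssim\log(2/r)$. This is the order of the energy of a model defect outside a tube of radius $r$.

\subsection{A few examples}

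\begin{example}
Theorem~\ref{th:main} covers $\NN=\Sp^{k-1}$ for every $k$. It also covers complex projective spaces and flag manifolds for $k=3$, and $\mathrm{SU}(l)$ for $k=4$. If $\Omega=B^k$ and $v$ is the identity of $\Sp^{k-1}$, then $u_0$ has a point singularity of non-zero degree. So the factor $1/(k-q)$ in~\eqref{W1q} is optimal.
\end{example}

\begin{example}
Let $\NN=\mathcal G/\mathcal H$, with $\mathcal G$ a compact connected Lie group and $\mathcal H$ a closed subgroup. The image of $\pi_1(\mathcal G)$ in $\pi_1(\NN)$ is central, and it has finite index because $\pi_0(\mathcal H)$ is finite. Hence Theorem~\ref{th:nonab} applies, in every dimension. This includes biaxial nematics, and also spinor condensates with an infinite non-Abelian fundamental group.
\end{example}

\section{The distance from the defects}\label{sect:scale}

We write $u$ for $u_\eps$ and set $D(x):=\min\{1,\dist(x,\Sigma)\}$. Let $\sd$ be the signed distance from $\partial\Omega$, positive outside. Fix $r_*>0$ such that $\sd$ and the projection $p$ onto $\partial\Omega$ are smooth on $\{|\sd|\leq r_*\}$, and put $\Omega^+:=\{\sd<r_*\}$. Let $\nu$ be a smooth, compactly supported field with $|\nu|\leq1$ and $\nu=\nabla\sd$ on $\{|\sd|\leq r_*/2\}$.

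\subsection{A reference map}

\begin{lemma}\label{lemma:ref}
There are a closed set $Z$, with $Z\cap\partial\Omega=\Sigma$, and maps $u^*=u^*_\eps\in W^{1,k}(\Omega^+,\R^m)$ with trace $v$ on $\partial\Omega$, such that:
\begin{enumerate}[label=(\roman*)]
\item $|\{\dist(\cdot,Z)<s\}\cap B_r|\lesssim s^kr^n$ for $s\leq r$, and $E_\eps(u^*,B_r\cap\Omega^+)\lesssim\lambda r^n$ for $r\geq\eps$, for every ball $B_r$;
\item on $\{\dist(\cdot,Z)\geq\eps\}$ we have $u^*\in\NN$ and $|\nabla u^*|\lesssim1/\dist(\cdot,Z)$, and $u^*=v\circ p$ at the points of this set outside $\Omega$.
\end{enumerate}
The set $Z$ can be chosen to miss a given point of $\Omega$.
\end{lemma}

\begin{proof}
Take a Whitney triangulation of $\R^d\setminus\Sigma$ whose simplices have diameter $\simeq cD$, with $c$ small. Define $U:=v\circ p$ outside $\Omega$ and on the closed $d$-simplices that meet $\partial\Omega$. As $\NN$ is $(k-2)$-connected, $U$ extends to the rest of the $(k-1)$-skeleton with $|\nabla U|\lesssim1/D$. On the remaining simplices, in order of increasing dimension, extend $U$ homogeneously from the barycentre.

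Let $Z$ be the union of $p^{-1}(\Sigma)\setminus\Omega$ and of the pieces of the dual $n$-skeleton on which the extension is singular. Then $|\nabla U|\lesssim1/\dist(\cdot,Z)$, and $\dist(\cdot,Z)\geq c_1D$ on $\partial\Omega$ for some $c_1>0$. A ball $B_r$ meets $\lesssim(r/a)^{n-1}$ Whitney simplices of size $a\leq r$. Summing over dyadic $a$ gives the first bound in (i).

Put $\tau:=\min\{\eps,c_1D\}$ and $u^*:=\min\{1,\dist(\cdot,Z)/\tau\}\,U$. This map has trace $v$, satisfies (ii), and has $|\nabla u^*|\lesssim1/\max\{\dist(\cdot,Z),\tau\}$. The region $\{\tau=\eps\}\cap B_r$ contributes $\lesssim\lambda r^n$ to its energy, and the rest of $B_r$ contributes $\lesssim\eps r^{n-1}$. Finally, $Z$ is nowhere dense, so we can move it off a given point by composing $U$ with a diffeomorphism supported in $\Omega$.
\end{proof}

In particular $E_\eps(u)\lesssim\lambda$. We extend $u$ to $\Omega^+$ by setting $u:=u^*$ outside $\Omega$.

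\subsection{Monotonicity}

Let $\theta(x,s):=s^{-n}E_\eps(u,B_s(x)\cap\Omega)$.

\begin{lemma}\label{lemma:mono}
For every $x\in\R^d$,
\begin{align}
 \theta(x,s)&\leq C\lambda&&\text{if } s\geq\sqrt\eps,\label{morrey}\\
 \theta(x,s)&\leq C\theta(x,Cr)+C\lambda\, r/D(x)&&\text{if }\sqrt\eps\leq s\leq r\leq cD(x).\label{mono}
\end{align}
\end{lemma}

\begin{proof}
This is trivial for $n=0$, so let $n\geq1$. If $B_r(x)\subseteq\Omega$, comparison with the homogeneous extension gives $E_\eps(u,B_r)\leq\frac rnE_\eps(u,\partial B_r)$. Hence $\theta(x,\cdot)$ is non-decreasing up to the radius $\dist(x,\partial\Omega)$.

\step{Step 1 (Boundary points)} Let $x_0\in\partial\Omega$. Put $\beta:=1$ if $x_0\in\Sigma$ and $\beta:=1/D(x_0)$ otherwise. Choose coordinates $(x',x_d)$ centred at $x_0$ and isometric at that point, in which $\Omega=\{x_d>0\}$. If $x_0\in\Sigma$, we take them to differ on $\partial\Omega$ from those of (H\textsubscript4) by an affine map, so that $\Sigma$ becomes an $(n-1)$-plane $\Sigma'$ through $0$. Otherwise we let $\Sigma'\subseteq\{x_d=0\}$ be any such plane. In both cases, for $|x'|\leq c/\beta$,
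\begin{equation}\label{radial}
 \big|\tfrac{x'}{|x'|}\cdot\nabla v\big|\lesssim\beta,\qquad|\nabla v|\lesssim1/\dist(x',\Sigma').
\end{equation}
Let $F(r)$ be the energy of $u$ on the half-ball $B_r^+$, computed in these coordinates. It differs from the true energy by a factor $1+O(r)$.

Let $\eps\leq r\leq c/\beta$ and $a:=\beta r$, and consider the lens $\mathcal L:=\{0<x_d<a(r-|x'|)\}$. Map $B_r^+\setminus\mathcal L$ onto $B_r^+$, affinely on each vertical segment. This map fixes the hemisphere and has gradient $\mathrm{Id}+O(a)$. On $B_r^+\setminus\mathcal L$ we use its composition with $u(rx/|x|)$, which has energy at most $(1+Ca)\frac rnF'(r)$. In the lens we put
\[
 W(x):=v\Big((1-t)x'+t\,\frac{rx'}{|x'|}\Big),\qquad t:=\frac{x_d}{a(r-|x'|)}.
\]
It has the correct values on both faces of $\mathcal L$, and~\eqref{radial} gives $|\nabla W|\lesssim1/\dist(x',\Sigma')$. Multiply $W$ by $\min\{1,\dist(x',\Sigma')/\min(\eps,\zeta)\}$, where $\zeta$ is the vertical distance from $\partial\mathcal L$. The traces do not change, and the energy in $\mathcal L$ becomes
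\[
 \lesssim r^{n-1}\int_0^{ar}\log\Big(2+\frac r{\min(\eps,\zeta)}\Big)\mathrm d\zeta\lesssim a\lambda r^n.
\]
By minimality, $F\leq(1+C\beta r)\frac rnF'+C\beta\lambda r^{n+1}$ for a.e.\ $r$. Thus $e^{C\beta r}(r^{-n}F(r)+\lambda)$ is non-decreasing, and
\begin{equation}\label{bdmono}
 \theta(x_0,s)\lesssim\theta(x_0,Cr)+\lambda\beta r\qquad\text{for }\sqrt\eps\leq s\leq r\leq c/\beta.
\end{equation}

\step{Step 2 (Conclusion)} To obtain~\eqref{mono}, use interior monotonicity until the ball touches $\partial\Omega$, then move the centre to $p(x)$ and apply~\eqref{bdmono}. By~\eqref{mono}, it suffices to prove~\eqref{morrey} for $s\geq cD(x)$. In that case either $s\gtrsim1$, or $B_s(x)$ lies in a ball of comparable radius centred on $\Sigma$. We conclude by~\eqref{bdmono} and $E_\eps(u)\lesssim\lambda$.
\end{proof}

\subsection{Definition of $\rho$}

We fix the constants in the following order. First, $A:=100(\sqrt d+2)$ and $\kappa:=10^{-3}/A$. Next, $r_0\in(0,1)$ is so small that $Ar_0$ is negligible compared with $r_*$ and $1/\|\nabla\nu\|_\infty$. Last, $\eta>0$ is chosen in Lemma~\ref{lemma:flux}. Define $\rho=\rho_\eps$ by
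\[
 \rho(x):=\min\Big\{r_0,\ \sqrt\eps+\dist(x,Z),\ \inf\big\{s+|x-y|\colon s\geq\sqrt\eps,\ \theta(y,s)\geq\eta\lambda\big\}\Big\}.
\]
This function is $1$-Lipschitz, and $\rho\geq\sqrt\eps$.

\begin{lemma}\label{lemma:rho}
The function $\rho$ satisfies~\eqref{porous}. If $\mu_\eps\rightharpoonup\mu$ and $x\notin Z\cup\spt\mu$, then $\liminf\rho_\eps(x)>0$.
\end{lemma}

\begin{proof}
For~\eqref{porous} we may assume that $s$ is smaller than a constant depending on $\eta$ and $r_0$. Let $\rho(x)<s$. By~\eqref{mono}, either $\dist(x,Z)\lesssim s/\eta$ or $\theta(x,Cs)\gtrsim\eta\lambda$. The points of the first kind are controlled by Lemma~\ref{lemma:ref}. By Vitali's lemma and~\eqref{morrey}, the points of the second kind in a ball $B_r$ are covered by $\lesssim(r/s)^n$ balls of radius $Cs$.

Now let $x\notin Z\cup\spt\mu$ and fix a small $r>0$. Then $\theta(y,Cr)=o(\lambda)$ uniformly for $|y-x|\leq r$. By~\eqref{mono}, $\theta(y,s)<\eta\lambda$ for such $y$ and $\sqrt\eps\leq s\leq r$, once $\eps$ is small. So $\rho_\eps(x)\geq r$.
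\end{proof}

Summing~\eqref{porous} over dyadic values of $s$ gives, for $r\leq1$ and $1\leq q<k$,
\begin{equation}\label{sums}
 \int_{B_r}\rho^{1-k}\lesssim r^{n+1},\quad
 \int_{\Omega^+\cap\{\rho<r\}}\rho^{1-k}\lesssim r,\quad
 \int_{\Omega^+\cap\{\rho>r\}}\rho^{-k}\lesssim\log\frac2r,\quad
 \int_\Omega\rho^{-q}\lesssim\frac1{k-q}.
\end{equation}

\section{Upper bounds}\label{sect:upper}

\subsection{Notation and sketch of the construction}

The aim of this section is the inequality
\begin{equation}\label{key}
 E_\eps(u,\Omega\cap\{\rho>r\})\lesssim\log\frac2r+\int_{\Omega\cap\{\rho<6r\}}\frac\rho r\,e_\eps(u)\qquad\text{for }0<r\leq r_0.
\end{equation}
It is obvious for $r<\eps^{1/4}$, so we fix $r\in[\eps^{1/4},r_0]$.

We triangulate space at the scale $\rho$ and record the difference between $u$ and $u^*$ by a $G$-valued $(k-1)$-cochain $\Psi$. Subtracting a cocycle $b$ from $\Psi$ creates no new defects. We look for $b$ such that $\Psi-b$ is bounded on average in $\{\rho>r\}$, while in $\{\rho<r\}$ the cocycle $b$ lives on the walls of a random grid of size comparable to $r$. A simplex meets these walls with probability $\lesssim\rho/r$, which explains the weight in~\eqref{key}. Essentially, $b$ is obtained by moving the vertices of the triangulation to the grid. This is a cochain version of the deformation of Federer and Fleming~\cite{FF}.

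Put $h:=\kappa\rho$. Let $e:=e_\eps(u)+e_\eps(u^*)$ in $\Omega^+$ and $e:=0$ elsewhere, and define
\[
 \omega(x):=1+\rho(x)^{-n}\int_{B(x,\rho(x)/2)}e,\qquad\tilde e:=\rho^{-k}\omega .
\]
By~\eqref{morrey} and Lemma~\ref{lemma:ref}, $\omega\lesssim\lambda$. For a $j$-dimensional cell $\sigma$ of size $h$, the scaled energy is $\hat E(w,\sigma):=h^{k-j}E_\eps(w,\sigma)$.

\begin{lemma}\label{lemma:cells}
Let $\sigma$ be a $j$-cell, uniformly bi-Lipschitz to a ball of radius $h\in[\eps,1]$. Let $\gamma\colon\partial\sigma\to\R^m$ and $\mathcal E:=1+\hat E(\gamma,\partial\sigma)$. If $j\leq k$, suppose that $\gamma$ is $\UU$-valued.
\begin{enumerate}[label=(\alph*)]
\item If $j<k$, or if $j=k$ and $[\gamma]=0$, there is a $\UU$-valued extension with $\hat E\lesssim\mathcal E$. It is $\NN$-valued if $\gamma$ is. If $j=k-1$, any $g\in G$ can be inserted in it at an extra cost $\lesssim1+|g|^{k'}$.
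\item If $j=k$, there is an extension with $\hat E\lesssim\lambda\mathcal E$.
\item If $j>k$, there is an extension with $\hat E\lesssim\mathcal E$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), interpolate linearly between $\gamma$ and $\Pi\gamma$ in a collar and apply Proposition~\ref{prop:fill}. For (c), take the homogeneous extension. For (b), multiply the homogeneous extension by $\min\{1,|x|/\eps\}$.
\end{proof}

\subsection{Choice of a triangulation}

We write $\I$ for the intersection index and $\M$ for the mass.

\begin{lemma}\label{lemma:random}
Let the vertices of a $j$-simplex $\tau$ be independent, each uniformly distributed in a ball of radius $\simeq s$. Suppose that these balls lie in a ball $B$ of radius $\lesssim s$. Then, for any function $g\geq0$ and any polyhedral $(d-j)$-chain $R$,
\[
 \E\int_\tau g\lesssim s^{j-d}\int_Bg,\qquad\E|\I(R,\tau)|\lesssim s^{j-d}\,\M(R\mres B).
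\]
\end{lemma}

\begin{proof}
The law of $\tau$ is dominated by a constant times that of $\tau'+y$. Here $\tau'$ has independent uniform vertices in $2B$, and $y$ is uniform in the ball centred at $0$ with the radius of $B$. For fixed $\tau'$, integrate in $y$ and use Fubini's theorem or the area formula.
\end{proof}

Subdivide barycentrically a decomposition of $\R^d$ into dyadic cubes whose size is a small multiple of $h$. Move the vertices independently and uniformly in balls of radius $ch$. For small $c$ the result is a triangulation $K$ with uniformly non-degenerate simplices, and $ch\leq\diam\sigma\leq h$ on each simplex $\sigma$ of positive dimension. Almost surely, $u$ and $u^*$ restrict to $W^{1,k}$ maps on the simplices in $\Omega^+$, with compatible traces.

By Lemma~\ref{lemma:random}, the probability that $\int_\sigma e$ exceeds $\Lambda$ times the bound on its mean is at most $1/\Lambda$. Each vertex lies in boundedly many simplices. By the local lemma, with $\Lambda$ a large constant, we can therefore fix $K$ so that
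\begin{equation}\label{goodK}
 \hat E(u,\sigma)+\hat E(u^*,\sigma)\lesssim\omega(x)\qquad\text{whenever }\sigma\subseteq\Omega^+\cap B(x,\rho(x)/4).
\end{equation}
Let $\sigma$ have dimension at most $k-1$, and rescale it to unit size. Then $u$ has $C^{1/k}$-seminorm $\lesssim\lambda^{1/k}$, and $\int_\sigma\dist^2(u,\NN)\lesssim\lambda\eps^{k/2}$. So $\dist(u,\NN)\to0$ uniformly on the $(k-1)$-skeleton, and the same holds for $u^*$.

All simplices are closed. We call a simplex \emph{exterior} if it does not meet $\Omega$, and a \emph{core} simplex if it meets $\{\rho\leq8\sqrt\eps\}$.

\subsection{The flux cochain}

For a $\UU$-valued map $w$ on the $(k-1)$-skeleton, let $o(w)(\tau):=[w_{|\partial\tau}]$ be its obstruction cochain on $k$-simplices. We construct a homotopy $H$ from $\Pi u^*$ to $\Pi u$ on the $(k-2)$-skeleton. It is stationary on exterior simplices. On the other cells $\sigma\times[0,h]$ it is given by Lemma~\ref{lemma:cells}(a), by induction on the dimension.

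For a $(k-1)$-simplex $\sigma$, the maps $\Pi u^*$, $\Pi u$ and $H$ together define a map on $\partial(\sigma\times[0,h])$. Let $\Psi(\sigma)\in G$ be its class. This is the difference cochain of obstruction theory~\cite[Chapter~V]{Whitehead}. It vanishes on exterior simplices. With the usual orientations, its coboundary is
\[
 \Xi:=\delta\Psi=o(u)-o(u^*).
\]
By~\eqref{goodK} and (K\textsubscript1),
\begin{equation}\label{Psibound}
 |\Psi(\sigma)|^{k'}\lesssim\omega(x)\qquad\text{whenever }\sigma\subseteq B(x,\rho(x)/4).
\end{equation}

\begin{lemma}\label{lemma:flux}
If $\eta$ is small enough, then $o(u)$ and $o(u^*)$ are bounded independently of $\eps$, and they vanish on non-core simplices.
\end{lemma}

\begin{proof}
Let $\tau$ be a $k$-simplex and $x\in\tau$. Rescale $\tau$ to the unit ball, which replaces $\eps$ by $\eps/h\lesssim\sqrt\eps$, and extend $u$ homogeneously to $B_2$. By (K\textsubscript1) we have $|o(u)(\tau)|\lesssim\lambda$, so (K\textsubscript2) applies and gives
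\[
 |o(u)(\tau)|\lesssim\omega(x)/\lambda\lesssim1,
\]
with constants independent of $\eta$. The same holds for $u^*$.

If $\tau$ is not a core simplex, then $\theta(x,\rho(x)/2)<\eta\lambda$ by the definition of $\rho$. Also $e_\eps(u^*)\lesssim\rho^{-k}$ on $B(x,\rho(x)/2)$. Hence $\omega(x)\lesssim1+\eta\lambda$. As $G$ is discrete, both classes vanish for small $\eta$ and $\eps$.
\end{proof}

Let $R$ be the polyhedral $(n+1)$-chain dual to $\Psi$ in the barycentric subdivision of $K$, so that $\I(R,\sigma)=\Psi(\sigma)$. Its boundary is dual to $\pm\Xi$. Put $\psi:=\sd-2h$. By Lemma~\ref{lemma:flux}, \eqref{porous} and~\eqref{Psibound},
\begin{gather}
 \spt R\subseteq\{\psi<0\},\qquad\spt\partial R\subseteq\{\rho\leq16\sqrt\eps\},\label{supports}\\
 \M(\partial R\mres B_s)\lesssim s^n\quad(s\geq\sqrt\eps),\qquad
 \M(R\mres T)\lesssim\int_T\tilde e^{\,1/k'}\quad(T\text{ a $d$-simplex}).\label{masses}
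\end{gather}
We extend $\Psi$ to affine $(k-1)$-simplices by $\Psi(\tau):=\I(R,\tau)$, and $\Xi$ to affine $k$-simplices by $\Xi(\tau):=\Psi(\partial\tau)=\pm\I(\partial R,\tau)$. Both are zero when two vertices coincide. Below, the vertices of $\tau$ will be independent random points together with the vertices of a face of $K$. Almost surely the indices are then well defined.

\subsection{A sparse cocycle}

Put $\ell:=2\kappa r$ and $\ell_j:=2^j\ell$ for $0\leq j\leq J$, where $\ell_J\in[r_0,2r_0)$. Given $y\in[0,\ell_J)^d$, the \emph{cubes of level $j$} are the sets $y+\ell_j(z+[0,1)^d)$, $z\in\Z^d$. They are nested. A simplex is \emph{cut at level $j$} if it is not contained in a single such cube. For uniformly distributed $y$,
\begin{equation}\label{cut}
 \mathbb P(\sigma\text{ is cut at level }j)\leq d\,\diam\sigma/\ell_j.
\end{equation}
Let $L(\sigma)$ be the number of levels $j$ with $\ell_j\geq\diam\sigma$ at which $\sigma$ is cut. By~\eqref{cut} and Minkowski's inequality,
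\begin{equation}\label{Lmoment}
 \E L(\sigma)^{k'}\lesssim\min\{1,\diam\sigma/\ell\}.
\end{equation}

A vertex is \emph{inner} if $\rho<r$ there, and \emph{outer} otherwise. A simplex is inner or outer if all its vertices are, and \emph{mixed} otherwise. Simplices with an inner vertex have diameter at most $\ell/2$. Finally, set
\[
 M(x):=r^{-n-1}\int_{B(x,r/2)}\tilde e^{\,1/k'} .
\]

\begin{lemma}\label{lemma:cocycle}
For each $y$ there is a $G$-valued $(k-1)$-cocycle $b$ on $K$ with the following properties. Here $x$ is any point of a $d$-simplex that contains $\sigma$.
\begin{enumerate}[label=(\roman*)]
\item If $\sigma$ is outer, $|\Psi(\sigma)-b(\sigma)|\lesssim L(\sigma)$.
\item If $\sigma$ is mixed, $|b(\sigma)|\lesssim\omega(x)^{1/k'}+L(\sigma)$.
\item If $\sigma$ is inner, $|b(\sigma)|\lesssim M(x)+L(\sigma)$, and $b(\sigma)=0$ unless $\sigma$ is cut at level $0$.
\item $b(\sigma)=0$ if $\psi\geq0$ on $\sigma$, or if $\sigma$ is inner and $\psi\geq-\ell$ on $\sigma$.
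\end{enumerate}
\end{lemma}

\begin{proof}
\step{Step 1 (Choice of representatives)} For each cube $Q$ of level $j$, with centre $c_Q$, pick a point $X_Q$ uniformly in the ball $B(c_Q+A\ell_j\nu(c_Q),\ell_j)$, all choices being independent. A family of cubes of levels $j$ and $j+1$ is \emph{adjacent} if the cubes of level $j+1$ that contain them touch pairwise.

Let $\tau$ be a $k$-simplex spanned by the points $X_Q$ of an adjacent family. By Lemma~\ref{lemma:random} and~\eqref{masses}, $\E|\Xi(\tau)|\lesssim1$. If $\tau$ is a $(k-1)$-simplex spanned by an adjacent family of level $0$, then $\E|\Psi(\tau)|\lesssim\ell^{-n-1}\M(R\mres B_\tau)$. Here $B_\tau$ is the ball of radius $3A\ell$ around the centre of one of the cubes. Each $X_Q$ belongs to boundedly many adjacent families, and only finitely many families matter. By the local lemma we can fix the points so that, for all these simplices,
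\begin{equation}\label{goodX}
 |\Xi(\tau)|\lesssim1,\qquad\text{respectively}\qquad|\Psi(\tau)|\lesssim\ell^{-n-1}\M(R\mres B_\tau).
\end{equation}
For a vertex $z$ of $K$, let $\phi_j(z):=X_Q$, where $Q\ni z$ has level $j$. There is one exception: $\phi_0(z):=z$ if $z$ is outer. We write $\phi_j\sigma$ for the affine simplex spanned by the images of the vertices of $\sigma$. Note that $|\phi_j(z)-z|\leq2A\ell_j$.

\step{Step 2 (Definition of $b$)} Order the vertices of $K$. For $j<J$ consider the prism operator
\[
 \mathsf P_j[z_0,\dots,z_i]:=\sum_{a=0}^i(-1)^a[\phi_{j+1}z_0,\dots,\phi_{j+1}z_a,\phi_jz_a,\dots,\phi_jz_i],
\]
which satisfies $\partial\mathsf P_j+\mathsf P_j\partial=\phi_j-\phi_{j+1}$. Since $\Xi$ vanishes on boundaries, the $(k-1)$-cochain $P_j:=\Xi\circ\mathsf P_j$ has
\begin{equation}\label{prism}
 \delta P_j=\Xi\circ\phi_j-\Xi\circ\phi_{j+1}.
\end{equation}

Next, consider the simplicial complex formed by the families of pairwise touching cubes of level $J$. Evaluating $\Psi$ on the points $X_Q$ gives a cochain on this complex. Its support has bounded diameter, and its coboundary is bounded by~\eqref{goodX}. Up to translations, there are only finitely many possibilities for the support and the coboundary. For each possibility choose, once and for all, a cochain supported in that set with that coboundary. Pulling it back to $K$, we obtain a cochain $P_J$ such that
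\begin{equation}\label{top}
 \delta P_J=\Xi\circ\phi_J,\qquad|P_J|\lesssim1,\qquad P_J(\sigma)=0\ \text{ whenever }\ \Psi(\phi_J\sigma)=0.
\end{equation}
We define
\[
 b:=\Psi\circ\phi_0-\sum_{j=0}^JP_j .
\]
By~\eqref{prism} and~\eqref{top}, $\delta b=0$.

\step{Step 3 (Proof of (i)--(iii))} Let $j<J$. The prism $\mathsf P_j\sigma$ lies within distance $4A\ell_j$ of $\sigma$. Suppose that $\diam\sigma>\ell_j$, or that $j=0$ and $\sigma$ has an outer vertex. By the choice of $\kappa$, the prism then lies in $\{\rho\geq r/2\}$, and $P_j(\sigma)=0$ by~\eqref{supports}.

In all other cases the simplices of $\mathsf P_j\sigma$ come from adjacent families, so $|P_j(\sigma)|\lesssim1$. If in addition $\sigma$ is not cut at level $j$, they have at most two distinct vertices, so $P_j(\sigma)=0$. Likewise $P_J(\sigma)=0$ if $\sigma$ is not cut at level $J$. Therefore
\[
 \sum_{j=0}^J|P_j(\sigma)|\lesssim L(\sigma).
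\]
If $\sigma$ is outer, then $\phi_0\sigma=\sigma$, and (i) follows. If $\sigma$ is mixed, then $\phi_0\sigma$ meets boundedly many $d$-simplices, all contained in $B(x,\rho(x)/4)$. Each affine piece of $R$ contributes at most its multiplicity to $\Psi(\phi_0\sigma)$, so~\eqref{Psibound} gives (ii). If $\sigma$ is inner, then $|\Psi(\phi_0\sigma)|\lesssim M(x)$ by~\eqref{goodX} and~\eqref{masses}. An inner simplex that is not cut at level $0$ is not cut at any level, and $\phi_0\sigma$ is a point. This proves (iii).

\step{Step 4 (Proof of (iv))} All displacements are at most $4Ar_0$, so we may assume that $\sigma$ lies in $\{|\sd|\leq r_*/4\}$. Fix $z_*\in\sigma$. Each non-zero displacement $\phi_j(z)-z$ of a vertex of $\sigma$ differs from $A\ell_j\nu(z_*)$ by at most $A\ell_j/100$. Hence every point of $\phi_j\sigma$ or $\mathsf P_j\sigma$ has the form $z+\xi$, with $z\in\sigma$ and $\xi$ in a narrow convex cone around $\nu(z_*)$. It follows that $\psi(z+\xi)\geq\psi(z)+|\xi|/2$. If $\sigma$ is inner, we also have $|\xi|\geq A\ell/2$. In both cases of (iv), all these simplices lie in $\{\psi\geq0\}$. We conclude by~\eqref{supports} and~\eqref{top}.
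\end{proof}

\subsection{Construction of the competitor}

A simplex is \emph{kept} if it is inner or exterior, and $b$ vanishes on all its $(k-1)$-faces. The kept simplices form a subcomplex. Let $\mathcal T$ be the set of $d$-simplices that are not kept. By Lemma~\ref{lemma:cocycle}(iv), every $T\in\mathcal T$ contains a point where $\psi<0$. Moreover, a $d$-simplex $T\not\subseteq\Omega$ that meets $\{\rho\leq\ell\}$ is inner and has $\psi\geq-\ell$, so it is kept. Thus, for $T\in\mathcal T$,
\begin{equation}\label{whereT}
 \sd\leq4h\ \text{ on }T,\qquad\text{and}\qquad\rho>\ell\ \text{ on $T$ unless }T\subseteq\Omega.
\end{equation}

\begin{lemma}\label{lemma:w}
For some choice of $y$ there is a map $w\in W^{1,k}(\Omega^+,\R^m)$, equal to $u$ on the kept simplices, such that
\begin{equation}\label{cost}
 \sum_{T\in\mathcal T}E_\eps(w,T)\lesssim\log\frac2r+\int_{\Omega\cap\{\rho<6r\}}\frac\rho r\,e_\eps(u).
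\end{equation}
\end{lemma}

\begin{proof}
\step{Step 1 (Definition of $w$)} Put $w:=u$ on the kept simplices, and $w:=u^*$ on the outer simplices of dimension at most $k-2$. These definitions agree, since $u=u^*$ outside $\Omega$. Extend $w$ to the rest of the $(k-2)$-skeleton by Lemma~\ref{lemma:cells}(a).

On this skeleton we build a homotopy $H'$ from $\Pi u^*$ to $\Pi w$. It equals $H$ on inner and exterior simplices, and it is stationary on outer ones. On the remaining simplices it is given by Lemma~\ref{lemma:cells}(a).

We want the difference cochain of $w$ and $u^*$, computed with $H'$, to be $\Psi-b$. This is already true on the kept $(k-1)$-simplices. On any other $(k-1)$-simplex $\sigma$, take the extension given by Lemma~\ref{lemma:cells}(a). Its difference class $g$ is controlled by (K\textsubscript1), and we insert $\Psi(\sigma)-b(\sigma)-g$.

Now $o(w)=o(u^*)+\delta(\Psi-b)=o(u)$, which vanishes on non-core simplices. We fill the $k$-simplices that are not kept by Lemma~\ref{lemma:cells}(a), or by (b) if they are core simplices. We fill those of higher dimension by (c).

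An outer simplex involves only the values of $u^*$, and $|\nabla u^*|\lesssim1/\rho$ there. So for $T\in\mathcal T$ and $x\in T$, summing over the $(k-1)$-faces $\sigma$ of $T$,
\[
 \hat E(w,T)\lesssim
 \begin{cases}
 1+\sum_\sigma|\Psi(\sigma)-b(\sigma)|^{k'}&\text{if $T$ is outer,}\\[2pt]
 \lambda_T\big(\omega(x)+\sum_\sigma|b(\sigma)|^{k'}\big)&\text{otherwise.}
 \end{cases}
\]
Here $\lambda_T:=\lambda$ for core simplices and $\lambda_T:=1$ for the others.

\step{Step 2 (Averaging)} An inner $T\in\mathcal T$ is cut at level $0$, and on a mixed one $\rho\simeq r$. By Lemma~\ref{lemma:cocycle} and~\eqref{Psibound}, the left-hand side of~\eqref{cost} is bounded by an expression that depends on $y$ only through the cuts. We average it, using~\eqref{cut}, \eqref{Lmoment} and $h^n\simeq\int_T\rho^{-k}$. Let $\Omega':=\{\sd<r_0\}$. For some $y$ we obtain the bound
\begin{equation}\label{avg}
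 \int_{\Omega'\cap\{\rho\geq r/2\}}\rho^{-k}
 +\frac1r\int_{\Omega'\cap\{\rho<2r\}}\big(1+\lambda\,\mathbf 1_{\{\rho\leq16\sqrt\eps\}}\big)\,\rho^{1-k}\big(\omega+M^{k'}\big),
\end{equation}
up to a constant factor. The first integral is $\lesssim\log(2/r)$. By H\"older's inequality and~\eqref{sums},
\begin{equation}\label{Mbound}
 M(x)^{k'}\leq r^{-(n+1)k'}\Big(\int_{B(x,r/2)}\rho^{1-k}\Big)^{\frac1{k-1}}\int_{B(x,r/2)}\rho\,\tilde e\ \lesssim\ r^{-n-1}\int_{B(x,r/2)}\rho\,\tilde e .
\end{equation}
Since $\omega\lesssim\lambda$, this gives $M^{k'}\lesssim\lambda$. By~\eqref{sums}, the term of~\eqref{avg} with the indicator function is then $\lesssim\lambda^2\sqrt\eps/r\lesssim1$.

For the remaining term we use~\eqref{Mbound}, Fubini's theorem and $\int_{B_r}\rho^{1-k}\lesssim r^{n+1}$. It is at most a constant times
\[
 \frac1r\int_{\Omega^+\cap\{\rho<3r\}}\rho\,\tilde e\ \lesssim\ \frac1r\int_{\Omega^+\cap\{\rho<6r\}}\big(\rho^{1-k}+\rho\,e\big).
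\]
In the last step we used Fubini's theorem again, and the fact that $\rho\simeq\rho(x)$ on $B(x,\rho(x)/2)$. Finally, $e_\eps(u^*)\lesssim\rho^{-k}$ on $\{\rho\geq2\sqrt\eps\}$, and the total energy of $u^*$ is $\lesssim\lambda$. So $\rho^{1-k}$ and $\rho\,e_\eps(u^*)$ contribute $\lesssim1+\lambda\sqrt\eps/r\lesssim1$, and~\eqref{cost} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{th:weighted}}

We still have to restore the boundary condition. Let
\[
 \Phi(x):=x+24\kappa\,(\rho(x)-\ell/2)_+\,\nu(x).
\]
The map $\Phi-\mathrm{Id}$ is $\frac18$-Lipschitz and bounded by $\rho/8$, so $\Phi$ is bi-Lipschitz.

Let $x\in\partial\Omega$, so that $\Phi(x)\notin\Omega$. If $\rho(x)<3\ell/4$, then $\rho(\Phi(x))<\ell$. Otherwise $\sd(\Phi(x))\geq8\kappa\rho(x)>4h(\Phi(x))$. By~\eqref{whereT}, $\Phi(\partial\Omega)$ meets no simplex of $\mathcal T$, so $w=u$ near it. Just outside $\partial\Omega$, the map $\Phi$ moves points along the normals, and only where $u=v\circ p$. Hence $w\circ\Phi$ has trace $v$.

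On $\{\rho\leq\ell/2\}$ we have $w\circ\Phi=w$. The rest of $\Omega$ is mapped into $\Omega^+\cap\{\rho>\ell/4\}$. A kept simplex is exterior or contained in $\{\rho<2r\}$. Therefore
\begin{align*}
 E_\eps(w\circ\Phi)\leq{}&E_\eps(u,\Omega\cap\{\rho\leq\ell/2\})+C\sum_{T\in\mathcal T}E_\eps(w,T)\\
 &+CE_\eps(u,\Omega\cap\{\ell/4<\rho<2r\})+CE_\eps(u^*,\Omega^+\cap\{\rho>\ell/4\}).
\end{align*}
Since $\ell\simeq r$, the last three terms are bounded by a constant times the right-hand side of~\eqref{key}. The first term has coefficient one, so it cancels in the inequality $E_\eps(u)\leq E_\eps(w\circ\Phi)$. This proves~\eqref{key}.

Let $0<\alpha\leq1/2$ and $Y:=\int_\Omega\rho^\alpha e_\eps(u)<\infty$. Multiply~\eqref{key} by $r^{\alpha-1}$ and integrate over $(0,r_0)$. As $\rho\leq r_0$, we get
\[
 \frac Y\alpha\leq\frac C{\alpha^2}+C\int_\Omega\rho\,e_\eps(u)\int_{\rho/6}^\infty r^{\alpha-2}\,\mathrm dr\leq\frac C{\alpha^2}+CY,
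\]
with $C$ independent of $\alpha$. For $\alpha\leq1/(2C)$ the last term is absorbed, and~\eqref{weighted} follows. It extends to larger $\alpha$ because $\rho\leq1$. The other claims are contained in Lemmas~\ref{lemma:ref} and~\ref{lemma:rho}. \qed

\section{Proof of Theorem~\ref{th:main}}\label{sect:proofA}

\step{Step 1 (Uniform bounds)} Pointwise, $|\nabla u_\eps|^q\leq\rho_\eps^{k-q}|\nabla u_\eps|^k+\rho_\eps^{-q}$. So~\eqref{W1q} follows from~\eqref{weighted} and~\eqref{sums}. Along a subsequence, $u_\eps\rightharpoonup u_0$ in $W^{1,q}(\Omega)$ for all $q<k$. The limit has trace $v$, and it is $\NN$-valued by (H\textsubscript3).

Given $x\in\overline\Omega\setminus(\Sigma\cup\spt\mu)$, choose $Z\not\ni x$ in Theorem~\ref{th:weighted}. Then $\rho_\eps$ is bounded below near $x$, and~\eqref{weighted} gives (i). Conversely, \eqref{weighted} forces $\rho_\eps(x)\to0$ at each $x\in\spt\mu$. By~\eqref{porous} and Fatou's lemma, $\spt\mu$ is a null set.

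\step{Step 2 (Strong convergence and minimality)} We adapt the argument of Luckhaus~\cite{Luckhaus}. Consider concentric balls $B_R$ compactly contained in $\Omega\setminus\spt\mu$. By (i) and Fatou's lemma, for a.e.\ $R$ there is a subsequence on which $E_\eps(u_\eps,\partial B_R)$ is bounded and $u_\eps\to u_0$ in $L^k(\partial B_R)$.

Fix a small $t>0$. After averaging over rotations and passing to a further subsequence, we find a grid of size $tR$ on $\partial B_R$ with two properties. First, the energies of $u_\eps$ and $u_0$ on its $j$-skeleton are $\lesssim t^{j+1-d}$ for all $j$. Second, $u_\eps\to u_0$ uniformly on its $(k-1)$-skeleton, by the Sobolev embedding.

We interpolate between $u_\eps$ and $u_0$ in a shell of thickness $tR$. Over the cells of dimension at most $k-1$ we use
\[
 \Pi\big((1-s)\Pi u_\eps+su_0\big)+(1-s)(u_\eps-\Pi u_\eps),\qquad0\leq s\leq1.
\]
The other cells of the shell have dimension greater than $k$, and we extend homogeneously in them. Since $f\simeq\dist^2(\cdot,\NN)$ on $\UU$, the energy of the shell is at most $Ct+o(1)$ as $\eps\to0$.

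Let $w\in W^{1,k}(B_R,\NN)$ have the trace of $u_0$, and fill the inner ball with a rescaled copy of $w$. By minimality, and letting $t\to0$ along a diagonal subsequence,
\[
 \limsup_{\eps\to0}E_\eps(u_\eps,B_R)\leq\frac1k\int_{B_R}|\nabla w|^k .
\]
Lower semicontinuity gives (iii). The choice $w=u_0$ gives the local statements in (ii), because the argument applies to every subsequence. Since $\spt\mu$ is closed and negligible, $\nabla u_\eps\to\nabla u_0$ in measure on $\Omega$. With~\eqref{W1q}, this implies strong convergence in $W^{1,q}(\Omega)$ for $q<k$.

\step{Step 3 (The singular set)} By its construction in~\cite{CO1,CO2}, $\mathbf S(u)$ is made of inverse images under $u$ of subsets of a fixed ball in $\R^m$. It does not change if we compose $u$ with the radial retraction onto a larger ball that contains $\NN$. The retracted maps $u_\eps$ are uniformly bounded and converge to $u_0$ in $W^{1,k-1}(\Omega)$. By (K\textsubscript3), $\mathbf S(u_\eps)\to\mathbf S(u_0)$ in $\Omega$, which proves (iv). \qed

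\section{Proof of Theorem~\ref{th:nonab}}\label{sect:proofB}

Let $k=2$ and $\Gamma:=\pi_1(\NN,z_0)$. We now denote by $G\cong\Z^i$ a central subgroup of $\Gamma$ of finite index $l$. The transfer $\pi\colon\Gamma\to G$, $\pi(g):=g^l$, is a homomorphism, and on $G$ it is multiplication by $l$. Writing $g$ as a coset representative times an element of $G$, we see that its word length is $\lesssim1+|\pi(g)|$.

Section~\ref{sect:scale} and Steps 1 and 2 of Section~\ref{sect:proofA} only use that $\NN$ is connected. We go through the points of Section~\ref{sect:upper} that need a change.

\step{Step 1 (Filling and lower bounds)} A null-homotopic loop lifts to the finite cover of $\NN$ with fundamental group $G$. The proof of Proposition~\ref{prop:fill} applies on that cover, so the proposition holds for $\NN$.

Next, let $w$ be a map on $B^2_2$ of energy $\mathcal E$, which is very close to $\NN$ outside $B_1$ and has a non-trivial boundary loop $g$. We replace (K\textsubscript2) by
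\begin{equation}\label{nonablower}
 \mathcal E\gtrsim(1+|\pi(g)|)\log\frac c{\eps\mathcal E}.
\end{equation}
This is the ball construction of Sandier~\cite{Sandier} and Jerrard~\cite{Jerrard}; see~\cite{MRVS} for general targets. After smoothing, the coarea formula covers $\{w\notin\UU\}$ by disjoint discs of total radius $\lesssim\eps\mathcal E$. Grow and merge them until the total radius is $1/4$. At each stage, $g$ is a product of conjugates of the loops on their boundaries. A circle of radius $s$ that carries a non-trivial loop $g'$ has energy $\gtrsim(1+|\pi(g')|)/s$. Integrating along the growth gives~\eqref{nonablower}.

\step{Step 2 (The flux)} For each vertex $z$, join $z_0$ to $\Pi u(z)$ and to $\Pi u^*(z)$ by paths of bounded length, using the same path if $z$ is exterior. Then $u$ and $u^*$ assign to each oriented edge $\sigma$ elements $a(\sigma),a^*(\sigma)\in\Gamma$. Put $\Psi:=\pi(a)-\pi(a^*)$. This cochain vanishes on exterior edges and satisfies~\eqref{Psibound}. By~\eqref{nonablower} and the proof of Lemma~\ref{lemma:flux}, $\delta\Psi$ is bounded, and $u$ and $u^*$ are null-homotopic on the boundary of each non-core triangle. Hence Lemma~\ref{lemma:cocycle} holds as it stands.

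\step{Step 3 (The competitor)} As $K$ triangulates $\R^d$, we can write $b=\delta\varphi$ with $\varphi$ a $G$-valued function on the vertices. Let $\beta:=\delta\lfloor\varphi/l\rfloor$, with the integer part taken in each component. Then $|l\beta-b|\lesssim1$, and $\beta$ vanishes wherever $b$ does.

Define $w:=u$ on the kept simplices and $w:=u^*$ at the outer vertices. On each remaining edge let $w$ represent $a(\sigma)\beta(\sigma)^{-1}$, with respect to the paths chosen for its endpoint values. We have
\[
 \pi\big(a\beta^{-1}\big)=\Psi-b+\pi(a^*)+O(1).
\]
So this can be done with scaled energy $\lesssim1+|\Psi-b|^2$ on outer edges and $\lesssim\omega+|b|^2$ on the others. Since $\beta$ is a cocycle with central values, the product around each triangle is the same for $w$ as for $u$. We fill the simplices of dimension two and higher as in Lemma~\ref{lemma:w}, with the same bounds. The rest of the proof is unchanged. \qed

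\appendix
\section{Extension with linear energy: Proof of Proposition~\ref{prop:fill}}

By the Arzel\`a-Ascoli theorem, a null-homotopic map from a sphere to $\NN$ with bounded Lipschitz constant extends to the ball with bounded Lipschitz constant. We can ask the extension to equal $z_0$ on a smaller ball of fixed radius. This applies to all cells of dimension at most $k-1$, and it settles the case $j=1$.

We start with the Lipschitz case. For $k\geq3$ the next lemma is contained in the work of Chambers, Dotterrer, Manin and Weinberger~\cite{CDMW}, whose idea we follow.

\begin{lemma}\label{lemma:lip}
Let $L\geq1$. A null-homotopic $L$-Lipschitz map $\partial[0,1]^k\to\NN$ has a $CL$-Lipschitz extension to $[0,1]^k$.
\end{lemma}

\begin{proof}
Take a grid of size $1/\lceil L\rceil$. Extend the map to the $(k-1)$-skeleton with Lipschitz constant $CL$, by $z_0$ on the cells that do not touch the boundary. The classes $o(Q)$ on the boundaries of the small cubes are bounded and sum to zero. They vanish unless $Q$ touches the boundary.

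It suffices to find a bounded $G$-valued flow through the interior faces whose divergence is $o$. Indeed, we then insert its opposite in the faces and fill each cube. We treat the cyclic factors of $G$ separately. For a finite factor, any flow along a spanning tree is bounded.

For a factor $\Z$, let $F$ be a union of small cubes. Then $|\sum_{Q\subseteq F}o(Q)|$ is at most a constant times the number of boundary cubes in $F$, and also at most a constant times the number of those outside $F$. By the trace inequality in $BV$, the smaller of these numbers is at most a constant times the number of faces between $F$ and its complement. The max-flow min-cut theorem now gives a bounded integer flow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fill}]
Let $j\geq2$ and $\mathcal E:=1+\int|\nabla\gamma|^k$. We use a division into good and bad Whitney cells, as is customary in the extension of traces.

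\step{Step 1 (Good and bad boxes)} Identify $\partial B^j$ with the boundary of a cube. Identify $B^j$ with the union of a central cell and the boxes $I\times[s_I/2,s_I]$, where $I$ is a dyadic $(j-1)$-cube of side $s_I\leq1$ in $\partial B^j$. The boxes form a tree whose root is the central cell. Let $I^*\subseteq\partial B^j$ be the concentric ball of radius $Cs_I$, and put
\[
 \mathcal E_I:=s_I^{k-j+1}\int_{I^*}|\nabla\gamma|^k .
\]
Then $\mathcal E_I$ does not increase from parent to child, and
\begin{equation}\label{boxsum}
 \sum_Is_I^{j-k}\mathcal E_I=\sum_Is_I\int_{I^*}|\nabla\gamma|^k\lesssim\mathcal E.
\end{equation}
A box is \emph{bad} if $\mathcal E_I\geq\eta_0$, where $\eta_0$ is a small constant. The root is declared bad. There are finitely many bad boxes, and the parent of a bad box is bad.

Let $V(x,s)$ be the mollification of $\gamma$ at scale $s$. As $k>j-1$, the oscillation of $\gamma$ on $I^*$ is $\lesssim\mathcal E_I^{1/k}$. On a good box we can thus set $w:=\Pi V$, and $|\nabla w|\lesssim\mathcal E_I^{1/k}/s_I$. Extend $w$ to the remaining cells of dimension at most $k-1$, with Lipschitz constant $\lesssim1/s_I$. If $j<k$, this defines $w$ everywhere. Each box has energy $\lesssim s_I^{j-k}\mathcal E_I$, and we conclude by~\eqref{boxsum}.

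\step{Step 2 (The case $j=k$)} The classes of $w$ on the boundaries of the bad boxes and of the root are bounded, and their sum is $[\gamma]=0$. For a bad box $I$, let $g_I$ be the sum of these classes over $I$ and its bad descendants. The number of bad descendants $i$ generations below $I$ is at most $\min\{2^{i(k-1)},C2^{-i}\mathcal E_I\}$. Summing over $i$, we get
\[
 |g_I|\lesssim\mathcal E_I^{1/k'} .
\]
Insert $-g_I$ in the face between $I$ and its parent, oriented as part of the boundary of the box $I$. This face belongs to no good box. After these insertions, $w$ is null-homotopic on the boundary of each bad box, with Lipschitz constant $\lesssim\mathcal E_I^{1/k}/s_I$. The same holds for the root, with constant $\lesssim\mathcal E^{1/k}$. Lemma~\ref{lemma:lip} fills each bad box with energy $\lesssim\mathcal E_I$, and the root with energy $\lesssim\mathcal E$. We conclude by~\eqref{boxsum}.
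\end{proof}

\end{document}
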